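\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}

\begin{document}

\title{Almost sure linear growth of multi-particle\\ diffusion limited aggregation with exclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that multi-particle diffusion limited aggregation with exclusion on $\Z^d$, $d\ge2$, almost surely encloses a linearly growing ball when the density is high. This was conjectured by Sidoravicius and Stauffer, who obtained it with positive probability. Moreover, the result holds after any finite initial depletion, and the speed in every direction approaches that of the Eden model as the density tends to one. The proof takes a timestepping argument for particles interacting through hitting times into a regime where the feedback is expanding.
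\end{abstract}

\section{Introduction}

Random growth fed by diffusing particles has been simulated for more than forty years, but few of its basic properties are proved. We consider a model in which each particle that hits a boundary advances it, and so brings it closer to the other particles. Such models describe dendritic growth and the freezing of supercooled liquids. The first question about them is whether the boundary moves at positive speed.

The model is multi-particle diffusion limited aggregation (MDLA), which goes back to \cite{RM} and \cite{Voss}. The aggregate starts as $A_0=\{0\}\subset\Z^d$, and every other site independently holds one particle with probability $\mu$. Each particle tries to jump to each neighbouring site at rate one, and jumps onto other moving particles are suppressed. When a particle tries to jump onto the aggregate $A_t$, it stops for ever and its own site is added to the aggregate. We write $\bar A_t$ for the union of $A_t$ and the finite components of its complement.

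For $d\ge2$ and $\mu$ close to one, \cite{SS} prove that there is $c>0$ with
\[
\PP\big(\bar A_t\supset\{x\in\Z^d:\|x\|\le ct\}\text{ for all }t\big)>0 .
\]
They conjecture that in fact
\begin{equation}\label{conj}
\PP\big(\bar A_t\supset\{x\in\Z^d:\|x\|\le ct\}\text{ for all large }t\big)=1 .
\end{equation}
The obstacle is that the origin may lie in a large empty region. The aggregate then grows slowly, as it would at low density, and pushes a layer of empty sites, or holes, ahead of itself. One has to exclude that this layer sustains itself for ever, as it does for $d=1$. Since a larger aggregate also absorbs more particles, there is no evident monotonicity to appeal to.

In one dimension, MDLA is a microscopic version of the supercooled Stefan problem (\citealp{CS}). The variant with independent particles has been analysed there by \cite{KS}, \cite{Sly} and \cite{ENS}, and related fronts by \cite{DT} and \cite{BFH}. For independent particles and $d\ge2$, \cite{Sly} shows that the diameter grows linearly almost surely at densities above one, and somewhat below. His proof uses that the particles are Poisson given the history of the aggregate, which is false under exclusion, and it does not show that a ball is enclosed. More recent work treats planar scaling limits (\citealp{NSZ}) and other attachment rules (\citealp{CPZ,PWZ}). We know of no proof of \eqref{conj} for any $d\ge2$ and $\mu<1$.

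Our starting point is the analysis by \cite{KR} of a numerical scheme for the McKean--Vlasov equation $Y_t=Y_0+W_t-\alpha\PP(\inf_{s\le t}Y_s\le0)$. They freeze the barrier during each step of a possibly non-uniform mesh, and compute the probability of crossing it from the positions of the particles. A misplaced barrier costs its displacement times the density of the running minimum. An induction over the steps then closes if the resulting feedback factor is less than one.

We apply this scheme to the tip of the aggregate. For $d\ge2$, a particle which narrowly misses the tip has a second chance to hit it, and at high density this makes the feedback factor greater than one. The induction now shows that a slow tip accelerates, however thick the layer in front of it. The comparison with a linear barrier and the use of sites beside the tip are ideas of \cite{Sly}. Here the timestep replaces the Poisson property: it is long enough for the crossing probability to concentrate, and short enough for the barrier to stay frozen.

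Freezing the aggregate over a step also shows that a hole cannot be carried along at any positive speed. This lets us spread the fast growth from the tip to all directions. For that part we follow the encapsulation strategy of \cite{SS}, see also \cite{DS}, and sort rare faults by scale as in \cite{Gacs} and \cite{DRS}. The outcome is a proof of \eqref{conj} with an asymptotically sharp speed. It does not use the theorem of \cite{SS}.

Section \ref{sec:main} sets up the process and states the results. Section \ref{sec:tip} treats the tip, Section \ref{sec:holes} the holes, and Section \ref{sec:space} the other directions. Section \ref{sec:as} completes the proof, and Section \ref{sec:concl} lists open questions. The lemmas are proved in the appendices.

\section{Assumptions and main results}\label{sec:main}

We allow any finite initial aggregate and any finite depleted region.

\begin{assumption}\label{ass}
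We have $d\ge2$ and $\mu\in[1/2,1]$. The set $A_0$ is finite, non-empty and connected. The sites of a finite set $H_0$, disjoint from $A_0$, are initially empty. All other sites are occupied independently with probability $\mu$.
\end{assumption}

We write $\|\cdot\|$ for the $\ell^1$ norm and $e_1,\dots,e_d$ for the unit vectors. For $\mu=1$ and $H_0=\emptyset$, MDLA is the Eden model, that is, first passage percolation with independent exponential edge weights of mean one. Let $\mathcal R_t$ be the set of sites with passage time at most $t$ from the origin. By \cite{Rich} and Theorem 2 in \cite{Kesten}, there is a norm $|\cdot|\le\|\cdot\|$, with closed balls $B(x,r)\subset\R^d$, such that for all $\delta,p>0$
\begin{equation}\label{shape}
\PP\big(B(0,(1-\delta)t)\cap\Z^d\subset\mathcal R_t\subset B(0,(1+\delta)t)\big)=1-O(t^{-p}).
\end{equation}
Our main result contains \eqref{conj}.

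\begin{theorem}\label{thm:main}
For every $d\ge2$ and $\delta\in(0,1/2)$ there is $\mu_0<1$ such that, for all $\mu\ge\mu_0$ and all $A_0,H_0$ as in Assumption \ref{ass}, almost surely
\[
B(0,(1-\delta)t)\cap\Z^d\subset\bar A_t\subset B(0,(1+\delta)t)\qquad\text{for all large }t .
\]
\end{theorem}

We construct the process by stirring. Each edge has a Poisson clock of rate one, and each ring has an independent coin with success probability $\mu$. These generate a filtration $(\F_t)$. Each site carries a \emph{label}, and at each ring the two labels on the edge are exchanged, even if the edge meets the aggregate. Thus every label performs a simple random walk, both forwards and backwards in time.

The labels on $A_0\cup H_0$ are \emph{spent} and the others are \emph{fresh}. A fresh label which jumps from a site $x$ into the aggregate is \emph{examined at $x$}: it becomes spent, and $x$ joins the aggregate if the coin succeeds. Let $D_t\supset A_t$ be the set of sites with spent labels, and call the elements of $H_t=D_t\setminus A_t$ \emph{holes}. A hole is a site known to be empty. A fresh label stands for a content which has not yet been inspected, and which is a particle with probability $\mu$ independently of all that has been seen. Hence $(A_t)$ has the law of MDLA, and the \emph{state} $(A_t,H_t)$ is a Markov chain.

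The next theorem, proved in Section \ref{sec:tip}, says that the tip halves the thickness of the layer in front of it.

\begin{theorem}\label{thm:tip}
There are $\mu_1<1$, $Q\ge1$ and an integer $n_*\ge10$, depending only on $d$, with the following property. Call a state $(A,H)$ \emph{$n$-open} if there is $z\in A$ such that
\[
x_1-z_1\le n+n^{-Q-1}\|x-z\|\qquad\text{for all }x\in A\cup H .
\]
If $\mu\ge\mu_1$, $n\ge n_*$ and the initial state is $n$-open, then the process visits an $(n/2)$-open state with probability at least $1-1/n$.
\end{theorem}

For $x\in\R^d$, let $[x]$ be the site with $x\in[x]+[-\frac12,\frac12)^d$, and put
\[
T(x)=\inf\{t\ge0:[x]\in\bar A_t\},\qquad
\mathcal E_\delta=\Big\{\limsup_{|x|\to\infty}T(x)/|x|\le1+\delta\Big\}.
\]
In Section \ref{sec:space} we show that one exposed tip is enough, whatever lies behind it.

\begin{theorem}\label{thm:space}
For every $\delta\in(0,1/2)$ there are $\mu_2<1$ and an integer $j_0$ such that $\PP(\mathcal E_\delta)\ge1/2$ whenever $\mu\ge\mu_2$, $A_0\supset\{0,e_1,\dots,j_0e_1\}$ and $x_1\le\|x\|/5$ for all $x\in H_0$.
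\end{theorem}

\section{Growth results}

Throughout, Assumption \ref{ass} holds, and constants $c,C>0$ depend neither on $\mu$ nor on the initial state.

A \emph{chain} in a time interval is a self-avoiding path whose edges ring in order during the interval. After loops are erased, a label moves along a chain. Likewise, every site of $A_t$ is the end of a chain from $A_0$, and every site of $D_t$ is the end of a chain from $D_0$. For an interval of length $t$ and $j\ge15dt$,
\begin{equation}\label{chain}
\PP(\text{a chain of length $j$ starts at }x)\le(2dt)^j/j!\le e^{-j},
\end{equation}
and the same bound holds for chains ending at $x$.

\subsection{Acceleration of the tip under timestepping}\label{sec:tip}

Theorem \ref{thm:tip} follows by induction over timesteps. The induction needs an estimate of the running minimum of one label (Lemma \ref{lem:min}), and an estimate of the probability that some label hits a frozen tip (Lemma \ref{lem:step}). Both are proved in Appendix \ref{app:tip}.

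Let $\beta\in(0,1)$ be the probability that the first three jumps of a label are $e_1,-e_2,-e_1$ and occur within one unit of time. For large $n$, set
\[
\varepsilon=\beta/20,\qquad \mu_1=1-\varepsilon,\qquad Q=7+3/\varepsilon,\qquad R=n^Q,\qquad \eta=n^{-Q-1}.
\]
A tip of speed $v$ will be shown to have advanced by at least $g_v(s)$ in the last $s$ units of time, where
\[
g_v(s)=0\quad\text{for }s\le v^{-3/2},\qquad g_v(s)=vs-v^{-2/3}\quad\text{for }s>v^{-3/2}.
\]

\begin{lemma}\label{lem:min}
Let $W$ be a walk on $\Z$ with $W_0=1$ which jumps to each neighbour at rate one. For small $v>0$ and $0\le u\le v^{-3/4}$,
\[
\PP\big(W_s\ge1-g_v(s-u)\text{ for all }s\ge0\big)\ge v(1-Cv^{1/12}).
\]
\end{lemma}

Given a time $t$, a site $z$ and a speed $v$, put $h=v^{-3/4}$ and $\Lambda=\{x\in\Z^d:\|x-z\|\le R,\ x_1>z_1\}$. A label is \emph{conforming} if its position $x$ at every time $t-s\in[0,t]$ satisfies
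\begin{equation}\label{conform}
\|x-z\|\le R,\qquad x_1-z_1\ge1-g_v(s).
\end{equation}
A label \emph{strikes} if it stays in $\Lambda$ from time $t$ until some time in $[t+\varepsilon h,t+h-1]$, and then either jumps to $z$, or jumps to $z+e_2$ and makes $e_1,-e_2,-e_1$ as its next three jumps within one unit of time. In both cases it arrives at $z$ by time $t+h$.

\begin{lemma}\label{lem:step}
Let $n$ be large, and fix $t\le\sqrt R$, $z\in\Z^d$ and $v\in[n^{-2},2n^{-1/2}]$. With probability at least $1-\exp(-cn^{1/16})$,
\begin{equation}\label{step}
\PP(\text{some conforming label strikes}\mid\F_t)\ge(1+\beta)(1-4\varepsilon)hv .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:tip}]
Translate so that the state is $n$-open with $z=0$. Call an event negligible if its probability is $O(n^{-p})$ for every $p$, uniformly in $\mu\ge\mu_1$ and in the state. Define
\[
X_t=\max_{x\in A_t}\big(x_1-2\eta\|x\|\big),
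\]
and let the tip $z_t$ be a maximiser, chosen by a fixed rule. The process $X$ is non-negative and non-decreasing on $[0,\infty)$. To account for the initial holes, set $A_{0-}=D_0$ and $X_{0-}=n$. Then
\begin{equation}\label{below}
(x-z_t)_1\le X_u-X_t+2\eta\|x-z_t\|\qquad\text{for }u\in\{0-\}\cup[0,t],\ x\in A_u .
\end{equation}

We use the non-uniform mesh given by
\[
t_0=2n^3,\quad v(t)=n^{-2}(t/t_0)^\varepsilon,\quad v_i=v(t_i),\quad h_i=v_i^{-3/4},\quad t_{i+1}=t_i+h_i .
\]
It ends at the first index $i_*$ with $v_{i_*}\ge n^{-1/2}$. Write $t_*=t_{i_*}$, $v_*=v_{i_*}$ and $V(t)=tv(t)$. For large $n$ we have $v_*\le2n^{-1/2}$ and $i_*\le t_*\le\sqrt R$. Since $V'=(1+\varepsilon)v$, we also have
\begin{equation}\label{dV}
(1+\varepsilon)\big(V(t_{i+1})-V(t_i)\big)\le(1+3\varepsilon)h_iv_i\le1 .
\end{equation}

First we locate the tip. By \eqref{chain}, outside a negligible event every chain in $[0,t_*]$ ending at any site $x$ has length at most $R+\eta\|x\|/4$. Each $x\in A_{t_*}$ is then within this distance of some $x'\in A_0$, so that
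\[
x_1\le n+\eta\|x\|+2\|x-x'\|\le3R+\tfrac32\eta\|x\| .
\]
As $X_t\ge0$, this gives $\|z_t\|\le6R/\eta$ for all $t\le t_*$.

The induction hypothesis at step $i$ is
\begin{equation}\label{hyp}
X_{t_i}-X_u\ge v_i(t_i-u)-v_i^{-2/3}\qquad\text{for all }u\in\{0-\}\cup[0,t_i].
\end{equation}
Call $i$ \emph{regular} if \eqref{hyp} holds and if \eqref{step} holds for $(t_i,z_{t_i},v_i)$. This event lies in $\F_{t_i}$. By the location of the tip, Lemma \ref{lem:step} and a union bound over polynomially many indices and sites, it is negligible that the second condition fails for some $i\le i_*$.

Let $i$ be regular. Since $t_i>v_i^{-3/2}$ and $X$ is non-decreasing, \eqref{hyp} gives $X_{t_i}-X_u\ge g_{v_i}(t_i-u)$ for the same $u$. Compare \eqref{conform} with \eqref{below}, noting that $2\eta R=2/n<1$. It follows that a conforming label started outside $D_0$ and has never visited the aggregate, so it is fresh.

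Also, $\Lambda$ is disjoint from the aggregate from time $t_i$ until the next examination at a site of $\Lambda$. If a fresh label strikes, such an examination takes place by time $t_{i+1}$. Indeed, unless there has been one already, this label is examined when it jumps from $\Lambda$ to $z_{t_i}+e_2$ or to $z_{t_i}$. The first such examination succeeds with conditional probability $\mu$, and then $X$ has increased by at least $1-2/n\ge1-\varepsilon$. Since $1-e^{-\varepsilon(1-\varepsilon)}\ge\varepsilon(1-2\varepsilon)$, we obtain
\[
\EE\big[e^{-\varepsilon(X_{t_{i+1}}-X_{t_i})}\mid\F_{t_i}\big]
\le1-\varepsilon(1-7\varepsilon)(1+\beta)h_iv_i\le e^{-\varepsilon(1+3\varepsilon)h_iv_i}.
\]

Let $j$ be the first index which is not regular, or $i_*$ if there is none. By \eqref{dV}, the process $\exp\big(-\varepsilon[X_{t_i}-(1+\varepsilon)V(t_i)]\big)$, stopped at $j$, is a supermartingale. We apply the maximal inequality from each starting index. Except with probability $i_*e^{-\varepsilon n^{1/4}}$,
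\begin{equation}\label{incr}
X_{t_j}-X_{t_i}\ge(1+\varepsilon)\big(V(t_j)-V(t_i)\big)-n^{1/4}\qquad\text{for all }i\le j .
\end{equation}
This implies \eqref{hyp} at step $j$. For $u\in[t_0,t_j]$, rounding $u$ up to the mesh gives
\[
X_{t_j}-X_u\ge V(t_j)-V(u)-1-n^{1/4}\ge v_j(t_j-u)-v_j^{-2/3},
\]
as $v_j^{-2/3}\ge n^{1/3}/2$. For $u<t_0$, we use $X_u\le X_{t_0}+n$ and $V(t_0)=2n$ to get
\[
X_{t_j}-X_u\ge v_jt_j+\varepsilon V(t_j)-5n-n^{1/4}.
\]
This suffices if $\varepsilon V(t_j)\ge5n$. Otherwise $t_j\le Ct_0$, so $v_j^{-2/3}\ge cn^{4/3}\ge6n$, and it suffices again. Hence, outside a negligible event, all indices are regular.

It remains to bound the layer at time $t_*$. By exponential martingales in each coordinate, the probability that a walk from the origin has norm above $v_*s/2+b$ at some time $s$ is at most $2de^{-cv_*b}$. We sum this over $x$ and $z$. Outside a negligible event, for all sites $x,z$ with $\|z\|\le6R/\eta$ and all $s\le t_*$, the label at $x$ at time $t_*$ was at time $t_*-s$ at a site $x'$ with
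\[
\|x-x'\|\le v_*s/2+n^{3/4}+\eta\|x-z\| .
\]
Take $z=z_{t_*}$ and $x\in D_{t_*}$. The label at $x$ is spent, so we can choose $u=t_*-s$, possibly $0-$, with $x'\in A_u$. By \eqref{below} and \eqref{hyp},
\[
x_1-z_1\le-v_*s+v_*^{-2/3}+2\eta\|x-z\|+2\|x-x'\|\le n^{1/3}+2n^{3/4}+4\eta\|x-z\| .
\]
Since $4\eta\le(n/2)^{-Q-1}$, the state at time $t_*$ is $(n/2)$-open.
\end{proof}

\subsection{Motion of the holes}\label{sec:holes}

A hole is \emph{born} at $x$ when an examination at $x$ fails. The holes in $H_0$ are born at time zero. We follow an individual hole by moving it across any ringing edge outside the aggregate, and leaving it in place when an edge to the aggregate rings. It is \emph{live} while it is outside $\bar A_t$. For $K\ge1$ and an integer $n\ge1$, let $E(x,n)$ be the event that some hole born at $x$ is live at a site $y$ with $|y-x|\ge n$, within time $2Kn$ of its birth.

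These events are dependent, but the following substitute for independence is enough. Consider a family of events, each with a specified subset of $\R^d$ as its \emph{support}. The family has \emph{product bounds} $p(\cdot)$ if $\PP(\bigcap_iE_i)\le\prod_ip(E_i)$ for any finitely many members with disjoint supports. We use three rules, which follow from H\"older's inequality and the union bound.
\begin{enumerate}
\item[(a)] If $k$ families have product bounds $p$, their union has product bounds $p^{1/k}$.
\item[(b)] If a family has product bounds $p$ and $p'$, it has product bounds $\sqrt{pp'}$.
\item[(c)] For countable unions of events with the same support, the bounds may be added.
\end{enumerate}

\begin{lemma}\label{lem:holes}
There are $c,C>0$, depending only on $d$ and $K$, such that the events $E(x,n)$, with supports $B(x,n)$, have product bounds $Ce^{-cn}$.
\end{lemma}

The proof, in Appendix \ref{app:holes}, rests on an alternative in each timestep. If few fresh labels are near the hole, the aggregate around it is almost frozen and the hole moves diffusively. If many are near, and the aggregate is near too, they trap the hole with probability bounded below.

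\subsection{Extension of the result in space}\label{sec:space}

We now prove Theorem \ref{thm:space}, and assume its conditions on the initial state. There is $a=a(d)\in(0,1/3]$ such that
\begin{equation}\label{cone}
|x-z|\ge a(|x|+|z|)\qquad\text{if }x\in\R_+e_1\text{ and }z_1\le\|z\|/5,
\end{equation}
because $\|x-z\|\ge\|x\|+\frac35\|z\|$ in this case. The inequality in \eqref{cone} also holds if $|z|\ge2|x|$ or $|x|\ge2|z|$. Since $d\ge2$, there is $\Gamma=\Gamma(d)\ge1$ such that any two points of a sphere $\partial B(z,r)$ are joined on it by a curve of $|\cdot|$-length at most $\Gamma r$. We fix $K=3(2\Gamma+5)/a$.

A lattice path which crosses a sphere does so at a point $x$ with $[x]$ on the path. Hence, if $T\le t$ on a sphere, then $T\le t$ on the ball which it bounds. Also, $\bar A_t$ is connected, so if it has sites both inside and outside a sphere, then $T\le t$ somewhere on the sphere.

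For a large number $\ell_0$, set $c_0=1+\delta/2$ and
\begin{gather*}
\ell_{k+1}=\ell_k^{3/2},\qquad m_k=\ell_k^{6/5},\qquad \rho_k=\ell_k^{5/4},\\
K_k=(1+2^{-k})K,\qquad b_k=4Km_k,\qquad c_{k+1}=c_k+100Km_k/\ell_{k+1}.
\end{gather*}
We take $\ell_0$ so large that $c_k\le1+\delta$ for all $k$.

For an edge $e$, let $\omega_e$ be the waiting time for its next ring, measured from the moment when one of its endpoints first lies in the aggregate. Restarting the clock at that moment from an independent copy does not change the law of the process. We may therefore take the $\omega_e$, on all edges, to be independent exponentials of mean one. A site $x$ is \emph{slow} if some site of $B(x,\ell_0+d)$ cannot be reached from $x$ by a path in $B(x,3\ell_0)$ of $\omega$-weight at most $c_0\ell_0$.

The set $S_0$ of faults consists of the slow sites and the sites at which some examination fails. Recursively, $x\in S_{k+1}$ if one of the following holds:
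\begin{itemize}
\item $x\in S_k$, and there is $x'\in S_k$ with $6m_k<|x-x'|\le2m_{k+1}$;
\item $E(x,n)$ occurs for some $n\in(\ell_k,\ell_{k+1}]$.
\end{itemize}

\begin{lemma}\label{lem:faults}
If $\ell_0$ is large, and then $\mu$ is close enough to one, $\PP(x\in S_k)\le\ell_k^{-6d}$ for all $x$ and $k$.
\end{lemma}

Let $N(z)$ be the largest $n$ for which $E(z,n)$ occurs, or zero if there is none. It is finite by Lemma \ref{lem:holes}. Put $\tau(z)=0$ for $z\in H_0$, and $\tau(z)=\min\{T(z'):z'\in\Z^d,\ \|z'-z\|\le1\}$ for other sites. No hole is born at $z$ before time $\tau(z)$. Define
\begin{gather*}
\Sigma_k=H_0\cup\{0\}\cup S_k\cup\{z:N(z)>\ell_k\},\\
w_k(x)=\inf_{z\in\Sigma_k}\big\{\tau(z)-2K(N(z)+1)+K_k|x-z|\big\}.
\end{gather*}
One should think of $w_k(x)$ as the earliest time at which a fault of level $k$ or higher can be felt at $x$. The next lemma is deterministic. It says that the aggregate keeps its speed as long as it stays ahead of $w_k$.

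\begin{lemma}\label{lem:path}
Let $\ell_0$ be large and $k\ge0$, and let $\gamma:[0,\lambda]\to\R^d$ be a curve parametrised by $|\cdot|$-length. If $T(\gamma(0))\le s<\infty$ and
\begin{equation}\label{ahead}
w_k(\gamma(t))>s+c_kt+b_k\qquad\text{for all }t\in[0,\lambda],
\end{equation}
then $T(\gamma(\lambda))\le s+c_k(\lambda+\ell_k)$.
\end{lemma}

These two lemmas are proved in Appendix \ref{app:space}.

\begin{proof}[Proof of Theorem \ref{thm:space}]
Choose $j_0$ with $|j_0e_1|\ge\rho_0$. Consider the event that
\[
S_k\cap B(0,2\rho_{k+1})=\emptyset\ \text{ for all }k,\qquad N(z)+1\le a(|z|+\rho_0)/4\ \text{ for all }z .
\]
By Lemmas \ref{lem:holes} and \ref{lem:faults}, it fails with probability at most $C\sum_k\ell_k^{-4d}+Ce^{-c\rho_0}$. This is below $1/2$ for suitable $\ell_0$ and $\mu_2$. We show that the event implies $\mathcal E_\delta$.

Let $\rho_k\le|x|\le\rho_{k+1}$. If $N(z)>\ell_k$, then $z\in S_{i+1}$ for some $i\ge k$. Hence every $z\in\Sigma_k$ outside $H_0\cup\{0\}$ has $|z|\ge2|x|$. Fix $j$ with $H_0\subset B(0,\rho_j/2)$. If $x\in\R_+e_1$ or $k\ge j$, then $|x-z|\ge a(|x|+|z|)$ for all $z\in\Sigma_k$. As $b_k/\rho_k$ is small, in these cases
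\begin{equation}\label{wlower}
w_k(x)-b_k\ge Ka|x|/2-b_k>(2\Gamma+5)|x| .
\end{equation}

We apply Lemma \ref{lem:path} at level $k$ to curves in the shell $\rho_k\le|x|\le\rho_{k+1}$. Along the positive first axis, where $T=0$ up to radius $\rho_0$, induction on $k$ gives $T\le2\rho_k$ at radius $\rho_k$. Curves on the sphere $|x|=\rho_j$ then give $T\le(2\Gamma+3)\rho_j$ on that sphere. Finally, radial segments give, by induction on $k\ge j$,
\[
T(x)\le(2\Gamma+3)\rho_j+(1+\delta)(|x|-\rho_j)+2\sum_{i=j}^k\ell_i\qquad\text{for }\rho_k\le|x|\le\rho_{k+1}.
\]
In each application, $s+c_kt\le(2\Gamma+4)|\gamma(t)|$, so \eqref{ahead} follows from \eqref{wlower}. The last sum is $o(\rho_k)$, and therefore $\mathcal E_\delta$ occurs.
\end{proof}

\subsection{Almost sure growth}\label{sec:as}

A bounded number of prescribed moves leads from the conclusion of Theorem \ref{thm:tip} to the hypothesis of Theorem \ref{thm:space}; see Appendix \ref{app:space}.

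\begin{lemma}\label{lem:link}
For every $j_0$ there is $\kappa>0$ such that, from any $n_*$-open state, the following has probability at least $\kappa$: some translate of the state at time one satisfies the conditions on $A_0$ and $H_0$ in Theorem \ref{thm:space}.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mu_0=\max(\mu_1,\mu_2)$. Every state is $2^jn_*$-open for some $j$. By Theorem \ref{thm:tip} and the strong Markov property, the process reaches an $n_*$-open state with probability at least $1-\sum_{i\ge1}2^{-i}/n_*\ge1/2$. The event $\mathcal E_\delta$ is invariant under shifts of space and time. By Lemma \ref{lem:link} and Theorem \ref{thm:space}, it thus has probability at least $\kappa/4$ from every state. Hence $\PP(\mathcal E_\delta\mid\F_t)\ge\kappa/4$ for all $t$, and L\'evy's zero--one law gives $\PP(\mathcal E_\delta)=1$.

On $\mathcal E_\delta$, the function $T$ is bounded on each large sphere and hence on each ball. The inner inclusion follows because $(1-\delta)(1+\delta)<1$.

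If $x$ joins the aggregate through the edge $xy$, it does so at least $\omega_{xy}$ later than $y$. Thus $A_t$ lies within $\omega$-passage time $t$ of $A_0$. By \eqref{shape} and the Borel--Cantelli lemma, $A_t\subset B(0,(1+\delta)t)$ for all large $t$. The same holds for $\bar A_t$, since from any site outside a ball some coordinate ray avoids the ball.
\end{proof}

\section{Conclusions}\label{sec:concl}

At high density, MDLA with exclusion recovers from every finite depletion, and almost surely encloses a ball which grows at nearly the Eden speed. The recovery comes from an induction over timesteps with a frozen barrier, in which the feedback factor $\mu(1+\beta)$ exceeds one.

Two questions are not answered here. Theorem \ref{thm:main} confines $\bar A_t/t$ between two nearby balls, but does not show that it converges for fixed $\mu$. Also, we do not know whether growth is linear at every density when $d\ge2$. An argument of the present kind would need an arbitrarily large gain in place of $1+\beta$, and so information on the roughness of the aggregate at large scales.

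\appendix

\section{Proof of Lemmas in Section \ref{sec:tip}}\label{app:tip}

\subsection{Proof of Lemma \ref{lem:min}}

\begin{proof}
Let $s_1=u+v^{-3/2}$, and let $\zeta$ be the time at which $W$ hits zero. By reflection, $\PP(\zeta>s)\le Cs^{-1/2}$. By optional stopping,
\[
\EE[W_{s_1};\zeta>s_1]=1,\qquad \EE[W_{s_1}^2;\zeta>s_1]=1+2\EE[\zeta\wedge s_1]\le Cv^{-3/4}.
\]
Let $\theta=v+O(v^3)$ be the positive root of $2\cosh\theta-2=\theta v$, so that $e^{-\theta(W_s+vs)}$ is a martingale. Then the minimum over $s\ge0$ of $W_{s_1+s}-W_{s_1}+vs$ is at least $-x$ with probability at least $\phi(x)=1-e^{-\theta x^+}$.

With $b=1+v^{-2/3}$, the probability in the lemma is therefore at least $\EE[\phi(W_{s_1}-b);\zeta>s_1]$. Since $\phi'\le\theta$, moving the barrier by $b$ costs at most $\theta b$, and $\phi(x-b)\ge\theta x-\theta^2x^2/2-\theta b$ for $x\ge0$. This gives the lower bound $\theta(1-C\theta v^{-3/4}-Cbv^{3/4})\ge v(1-Cv^{1/12})$.
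\end{proof}

\subsection{Proof of Lemma \ref{lem:step}}

We need a version with killing of the negative correlation inequality in Chapter VIII of \cite{Liggett}. Mark a deterministic set of labels at time zero. Let $\Lambda_s$ be deterministic finite sets which change finitely often. Let $\xi_s(x)$ be the indicator that the label at $x$ at time $s$ is marked and was in $\Lambda_u$ at all times $u\le s$. We claim that
\begin{equation}\label{neg}
\EE\prod_x\big(1-a_x\xi_s(x)\big)\le\prod_x\big(1-a_x\EE\xi_s(x)\big)\qquad\text{for }a_x\in[0,1].
\end{equation}
Both sides are affine in each $a_x$, so it suffices to take $a$ to be the indicator of a set $S$. Call the two sides $G_s(S)$ and $\Pi_s(S)$, and let $p(x)=1-\EE\xi_s(x)$. While $\Lambda_s$ is constant, $\partial_sG=\mathcal LG$, where $\mathcal L$ generates the stirring of $S$ with deletion of the points which leave $\Lambda_s$. Since $p$ solves the discrete heat equation in $\Lambda_s$ and equals one outside,
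\[
\partial_s\Pi(S)=\mathcal L\Pi(S)+\sum_{\text{edges }xy\subset S}(p(x)-p(y))^2\,\Pi(S\setminus\{x,y\})\ge\mathcal L\Pi(S).
\]
So the inequality $G\le\Pi$, which holds at time zero, persists. It also persists when $\Lambda_s$ changes, as this just replaces $S$ by its intersection with the new set. This proves \eqref{neg}. In particular, $\EE[\xi_s(x)\xi_s(y)]\le\EE\xi_s(x)\,\EE\xi_s(y)$ for $x\ne y$.

\begin{proof}[Proof of Lemma \ref{lem:step}]
For a label at $x\in\Lambda$ at time $t$, let $f_0(x)$ be the probability that it first leaves $\Lambda$ during $[t+\varepsilon h,t+h-1]$, by a jump to $z$. Define $f_1(x)$ in the same way with $z+e_2$. The label strikes with probability $f=f_0+\beta f_1$. Its second coordinate is independent of the time at which its first coordinate reaches $z_1$, so $f\le C(\varepsilon h)^{-1/2}$.

Mark all labels, and let $\Lambda_s$ be given by \eqref{conform} up to time $t$ and by $\Lambda$ afterwards. Put $F=\sum_xf(x)\xi_t(x)$. Since each edge rings at rate one,
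\[
\EE F=\int_{\varepsilon h}^{h-1}\big(\EE\xi_{t+u}(z+e_1)+\beta\,\EE\xi_{t+u}(z+e_1+e_2)\big)\,du .
\]
Follow the label at either site backwards in time. By Lemma \ref{lem:min} and \eqref{chain}, each expectation is at least $v(1-Cv^{1/12})-e^{-R/2}$. Hence $\EE F\ge(1+\beta)(1-2\varepsilon)hv$. By \eqref{neg}, the Chernoff bound for the lower tail of $F$ holds as for independent summands, and
\[
\PP\big(F<(1+\beta)(1-3\varepsilon)hv\big)\le\exp(-ch^{3/2}v)\le\exp(-cn^{1/16}).
\]

Now condition on $\F_t$, outside this event. Since $f\le Ch^{-1/2}=o(hv)$, we can choose conforming labels whose values of $f$ have a sum between $(1+\beta)(1-3\varepsilon)hv$ and $3hv$. Mark only these, and define $\xi$ anew from time $t$. Let $Z'$ count the marked labels which strike. Let $Z\ge Z'$ count those which first leave $\Lambda$ at $z$ or $z+e_2$ during $[t+\varepsilon h,t+h-1]$. Then $\EE Z\le3hv/\beta$.

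Let $\psi_s(x)$ be the probability that a label at $x$ at time $s$ goes on to make such an exit. Counting pairs by the earlier exit, with $y$ ranging over $z+e_1$ and $z+e_1+e_2$,
\[
\EE\binom Z2=\int_{t+\varepsilon h}^{t+h-1}\sum_y\sum_{x\ne y}\EE[\xi_s(y)\xi_s(x)]\,\psi_s(x)\,ds\le(\EE Z)^2 .
\]
Here we used negative correlation and $\sum_x\EE\xi_s(x)\psi_s(x)\le\EE Z$. Thus $\PP(Z'\ge1)\ge\EE Z'-(\EE Z)^2$, which gives \eqref{step} because $hv=v^{1/4}$ is small.
\end{proof}

\section{Proof of Lemma \ref{lem:holes}, Section \ref{sec:holes}}\label{app:holes}

We use the Varopoulos--Carne bound (\citealp{Carne}): a symmetric Markov kernel $P$ whose moves are along the edges of a graph satisfies $P^j(x,y)\le2\exp(-\mathrm{dist}(x,y)^2/2j)$. A walk which crosses each edge of a fixed subgraph of $\Z^d$ at rate one makes steps of such a kernel at rate $2d$. In time $h$ it makes at most $4dh$ steps, except with probability $e^{-ch}$. Hence, uniformly in the subgraph,
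\begin{equation}\label{carne}
\PP(\text{the walk reaches $\|\cdot\|$-distance $h^{2/3}$ by time }h)\le Ce^{-ch^{1/3}} .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:holes}]
We use a uniform mesh with a large integer step $h$, and put $r=h^2$. Suppose that a live hole is at $z$ at the start of a step, when the aggregate is $A$. Let $U$ be the set of sites joined to $z$ by a path outside $A$ of length at most $3r$. In each of two cases we define an event $G$. Given the past, it depends only on the clocks and coins of this step within $\|\cdot\|$-distance $4r$ of $z$.

\emph{Case 1: $U$ contains at least $3^d$ fresh labels and a neighbour $y$ of $A$.} Let $\mathcal Q$ be the cube of $3^d$ sites centred at $y$, and let $W$ be the component of $y$ in $\mathcal Q\setminus A$. As $U\cup W$ is connected, a bounded number of exchanges within it puts the hole at $y$ and fresh labels on $W\setminus\{y\}$. The set $\mathcal Q\setminus\{y\}$ meets $A$, and it is connected because $d\ge2$. So every component of $W\setminus\{y\}$ is adjacent to $A$, and its sites can be attached one by one. This encloses $y$.

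Let $G$ be the event that the edges meeting $U\cup W$ ring in exactly this way during the step, and that the coins succeed. Its probability is at least some $\kappa(h)>0$. On $G$, the hole stays within distance $4r$ of $z$ and ceases to be live.

\emph{Case 2: all other situations.} For $F\subset U$ with fewer than $3^d$ elements, consider the \emph{frozen stirring} which, throughout the step, uses only the edges not meeting $A\cup F$. Let $G$ be the event that
\begin{itemize}
\item there is no chain of length $r$ within distance $4r$ of $z$, and
\item in none of the frozen stirrings does a label starting within distance $2r$ of $z$ move a distance $h^{2/3}$.
\end{itemize}
The number of sets $F$ and starting sites is polynomial in $h$. By \eqref{chain} and \eqref{carne}, $\PP(G^c)\to0$ as $h\to\infty$, uniformly in the state.

Assume $G$, and let $U_1$ be defined like $U$ with length $r$. Every site to which the hole tries to jump lies in $A\cup U_1$. Fewer than $3^d$ sites of $U_1$ join the aggregate during the step. Indeed, if $U$ has no neighbour of $A$, an attachment in $U_1$ would need a chain of length $r$. Otherwise $U$ has fewer than $3^d$ fresh labels, and each attachment in $U_1$ uses up one of them, since fresh labels move along chains outside $A$. Between these attachments, the hole follows a label of one of the frozen stirrings, and that label started within distance $2r$ of $z$. Hence the hole moves at most $2\cdot3^dh^{2/3}$.

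\emph{The recursion.} Fix $x$ and $n\ge10r$; smaller $n$ are covered by enlarging $C$. Suppose that $|z-x|<n/2$. Let $J$ be the length of the longest chain of the step which starts at $z$ and lies in $B(x,n)$. It bounds the displacement of the hole while the hole stays in that ball. By \eqref{chain}, $\EE[J^2e^{2J/h}]\le Ch^2$. For $0<\theta\le1/h$, define
\[
\Phi=e^{-\theta h/16K}\times
\begin{cases}
\mathbf 1_{G^c}\,e^{\theta J}&\text{in Case 1},\\
\exp\big(\theta(2\cdot3^dh^{2/3}+J\mathbf 1_{G^c})\big)&\text{in Case 2}.
\end{cases}
\]
In Case 2, $\EE e^{\theta J\mathbf 1_{G^c}}\le1+C\theta h\,\PP(G^c)^{1/2}$. So we can fix $h$ such that the conditional mean of $\Phi$ is at most one for all such $\theta$. In Case 1, the mean is at most $1+C\theta h-\kappa(h)$, and we fix $\theta$ so that this is at most one too.

Let $E_i(x,n)$ be the event $E(x,n)$ for the hole born at the $i$th failure at $x$, with $i=0$ for an initial hole. Split it into $E_i'$, where this hole makes at least $n/4$ jumps within time $h$ of its birth, and the rest $E_i''$. Consider finitely many triples $(x,n,i)$ with disjoint balls $B(x,n)$.

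For $E_i'$, count the jumps of each hole during the time $h$ after its birth, stopping at $\lceil n/4\rceil$. These counting processes have no common jumps, and each has total compensator at most $2dh$. The exponential martingale of their sum gives product bounds $e^{4dh-n/4}$.

For $E_i''$, multiply the factors $\Phi$ over the steps at whose start the hole has been born, is live, and has not yet reached distance $n/2$ from $x$. In any one step, the factors for different balls are conditionally independent. So the product over all the holes is a non-negative supermartingale with initial value one.

On $E_i''$, the hole covers a distance of at least $n/4$ in these steps, and there are at most $2Kn/h+1$ of them. The event $G$ of Case 1 occurs in none of them, since the hole reaches distance $n$ while live. Its factors therefore multiply to at least
\[
\exp\Big(\frac{\theta n}4-\frac{\theta(2Kn+h)}{16K}\Big)\ge e^{\theta n/8-1}.
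\]
The maximal inequality gives product bounds $e^{1-\theta n/8}$.

By rules (a) and (c), the events $E_i(x,n)$ have product bounds $Ce^{-cn}$. They also have product bounds $2^{-i}$, because each examination fails with conditional probability at most $1/2$, and none follows a success at the same site. Rules (b) and (c) complete the proof.
\end{proof}

\section{Proof of Lemmas in Sections \ref{sec:space} and \ref{sec:as}}\label{app:space}

\subsection{Proof of Lemma \ref{lem:faults}}

\begin{proof}
We use three families of basic events: that $x$ is slow, with support $B(x,3\ell_0)$; that an examination at $x$ fails, with support $\{x\}$; and $E(x,n)$. They have product bounds $\PP(0\text{ is slow})$, $1-\mu$ and $Ce^{-cn}$, respectively. By rule (a), the cube roots of these numbers, which we call weights, are product bounds for all of them together.

By induction on $k$, the event $\{x\in S_k\}$ is covered by countably many intersections of basic events, each having disjoint supports inside $B(x,3m_k)$. Here we use that $B(x,3m_k)$ and $B(x',3m_k)$ are disjoint if $|x-x'|>6m_k$. Let $p_k$ be the sum, over this cover, of the products of the weights. Then $\PP(x\in S_k)\le p_k$, where
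\[
p_0=\PP(0\text{ is slow})^{1/3}+(1-\mu)^{1/3},\qquad p_{k+1}\le Cm_{k+1}^dp_k^2+Ce^{-c\ell_k}.
\]
Geodesics from the origin to sites of $\mathcal R_t$ stay in $\mathcal R_t$. So \eqref{shape} with $t=c_0\ell_0$ shows that $\PP(0\text{ is slow})$ decays faster than any power of $\ell_0$, and we can arrange $p_0\le\ell_0^{-6d}$. If $p_k\le\ell_k^{-6d}$, then $p_{k+1}\le C\ell_k^{-10d}+Ce^{-c\ell_k}\le\ell_k^{-9d}=\ell_{k+1}^{-6d}$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:path}}

\begin{proof}
Cutting the curve into pieces of length $\ell_k$, we see that the lemma at level $k$ follows from the statement
\begin{equation}\tag{$P_k$}
|x-y|\le\ell_k\ \text{ and }\ T(x)+b_k<w_k(x)\quad\Longrightarrow\quad T(y)\le T(x)+c_k\ell_k .
\end{equation}
We prove this by induction on $k$, using $c_k\le2$ and $K\le K_k\le2K$.

Suppose that a hole born at $z$ is live at $x'$ at time $t$. By the definition of $N(z)$, we have $t\ge\tau(z)+2K(|x'-z|-N(z)-1)$. Since $z\in\Sigma_0$, this gives $t\ge w_0(x')$. Under the hypothesis of $(P_0)$, we have $w_0>T(x)+2\ell_0$ on $B([x],3\ell_0)$. So this ball contains no live hole up to time $T(x)+2\ell_0$. Moreover, $[x]$ is not slow, since otherwise $w_0([x])\le\tau([x])\le T(x)$.

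Take a path from $[x]$ to $[y]$ in the ball with weight at most $c_0\ell_0$. We claim that $T(x'')\le T(x')+\omega_{x'x''}$ for its successive edges $x'x''$. If $x''$ were still outside the filled aggregate at that time, then $x'$ would have been in the aggregate itself at time $T(x')$. The edge would therefore have rung by then with $x'$ in the aggregate, leaving a live hole at $x''$. This proves $(P_0)$.

Now assume $(P_k)$, and write $\ell=\ell_k$, $m=m_k$, $L=\ell_{k+1}$, $M=m_{k+1}$. Suppose that $(P_{k+1})$ fails. The function $T$ takes finitely many values below any level, so we can choose a counterexample $(x,y)$ with $s=T(x)$ minimal.

We first show that
\begin{equation}\label{late}
T(x')>s-K_{k+1}|x'-x|\qquad\text{whenever }|x'-x|\ge L .
\end{equation}
If not, move from $x'$ straight towards $x$ in steps of length $L$. Inductively, each point $x''\ne x$ so reached satisfies $T(x'')\le s-K_{k+1}|x''-x|$. This is less than $s$, and also less than $w_{k+1}(x'')-b_{k+1}$, as $w_{k+1}$ is $K_{k+1}$-Lipschitz. By minimality, $(P_{k+1})$ applies at $x''$, and the next step takes time at most $2L$. We arrive at $T(x)\le s-(K_{k+1}-4)|x'-x|<s$, a contradiction.

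Next we separate the faults. Any $z\in\Sigma_k\setminus\Sigma_{k+1}$ has $N(z)\le\ell$ and lies in $S_k\setminus S_{k+1}$. Hence $I=(\Sigma_k\setminus\Sigma_{k+1})\cap B(x,M)$ has diameter at most $6m$. Write $w_k=\min(w',w'')$, where $w''$ is the infimum over $I$ and $w'$ is the infimum over the rest of $\Sigma_k$. At $x$, a point of $\Sigma_{k+1}$ contributes more than $s+b_{k+1}$. By \eqref{late}, any other point of $\Sigma_k\setminus I$ contributes at least $s+2^{-k-1}KM-2K(\ell+2)$. For large $\ell_0$, it follows that
\begin{equation}\label{wprime}
w'(u)\ge s+20KL-K_k|u-x|\qquad\text{for all }u\in\R^d .
\end{equation}

If \eqref{ahead} holds on the segment from $x$ to $y$, then $T(y)\le s+c_k(L+\ell)\le s+c_{k+1}L$. So it fails at some point $p$ of the segment. By \eqref{wprime}, the failure is due to $w''$, and in particular $I\neq\emptyset$.

Pick $z\in I$, let $r=100m$, and let $\sigma$ be the minimum of $T$ on $\partial B(z,r)$. Since $0\in\Sigma_{k+1}$ and $\tau(0)=0$, we have $4KM<w_{k+1}(x)\le2K|x|$. Thus $|z|>M$, and the origin is outside this sphere. The aggregate must therefore meet the sphere before it comes next to $I$, so $\tau\ge\sigma$ on $I$. Consequently,
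\begin{equation}\label{wsecond}
w''(u)-b_k\ge\sigma+K_k(|u-z|-11m)\qquad\text{for all }u\in\R^d ,
\end{equation}
and the failure at $p$ gives
\begin{equation}\label{fail}
\sigma+K_k|p-z|\le s+c_k|p-x|+22Km .
\end{equation}

We now go round the fault. Consider curves which start on the sphere at a point where $T=\sigma$, and run along the sphere for a length of at most $\Gamma r$. If $y$ is outside the sphere, take such a curve ending on the segment from $z$ to $y$, and continue it radially to $y$. We check \eqref{ahead} with starting time $\sigma$.

A point $u$ of such a curve has $|u-z|\ge r$ and parameter $t\le\Gamma r+|u-z|$. As $K\ge3(\Gamma+1)$,
\[
c_kt\le2(\Gamma+1)|u-z|<K_k(|u-z|-11m),
\]
so \eqref{wsecond} gives the inequality for $w''$. Also, $|u-z|+|u-y|\le|y-z|+2r$, and hence $|u-z|+|u-x|\le|p-z|+2L+2r$. By \eqref{fail},
\[
\sigma+c_kt+b_k+K_k|u-x|\le s+2L+4KL+Cm<s+20KL,
\]
so \eqref{wprime} gives the inequality for $w'$.

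The lemma at level $k$ now yields $T(y)\le\sigma+c_k(\Gamma r+|y-z|+\ell)$. If $y$ is inside the sphere, this follows from the bound on the whole sphere. Using \eqref{fail} and $c_k\le K_k$ once more,
\[
T(y)\le s+c_k(|p-x|+|y-p|)+22Km+2(\Gamma r+\ell)\le s+c_kL+100Km=s+c_{k+1}L .
\]
So $(x,y)$ is not a counterexample, and $(P_{k+1})$ holds.
\end{proof}

\subsection{Proof of Lemma \ref{lem:link}}

\begin{proof}
Translate so that $0\in A_0$ and $x_1\le n_*+\|x\|/10$ on $D_0$. Let $j$ be the largest integer with $je_1\in A_0$, so that $0\le j\le2n_*$. Consider the segment $\{ie_1:j<i\le5n_*+j_0\}$ together with the branch $\{4n_*e_1+ie_2:1\le i\le2n_*\}$. The segment contains at most $2n_*$ holes, and all labels on the branch are fresh. A bounded number of rings therefore moves these holes onto the branch, and then attaches the sites of the segment in order.

Let $R'$ be a large constant. We require that during $[0,1]$ the edges meeting $\{\|x\|\le R'\}$ ring in exactly this way, with successful coins. This has probability bounded below. By \eqref{chain}, independently and with probability at least $1/2$, every chain of other edges ending at a site $x$ with $\|x\|>R'$ has length at most $\|x\|/20$.

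On these events, each hole $x$ at time one lies on the branch or within distance $\|x\|/20$ of $D_0$. In both cases $x_1\le4n_*+\|x\|/5$. With $o=5n_*e_1$, this gives $(x-o)_1\le\|x-o\|/5$. The aggregate contains $o,o+e_1,\dots,o+j_0e_1$, so the translate by $-o$ has the required form.
\end{proof}

\end{document}
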